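\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[inline]{enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sign}{sgn}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\sym}{\mathcal{S}}
\newcommand{\alt}{\mathcal{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
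\newcommand{\md}[1]{\lvert #1 \rvert}

\begin{document}

\title[Local cohomology of invariant rings of permutation groups]{Local cohomology and the Cohen--Macaulay property for invariant rings of permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a group $G$ permute the variables of a polynomial ring $S$. We compute every local cohomology module of $S^{G}$ at its irrelevant ideal, over any noetherian coefficient ring, in terms of the orbit spaces $\RR^{n}/H$ for the stabilisers $H$ of monomials. For each prime $p$, we then classify the permutation groups whose invariant ring in characteristic $p$ is Cohen--Macaulay, and those for which it is $F$-rational. We also find the depth of the ring of multisymmetric polynomials. The formula holds more generally for normal affine semigroup rings. From this we deduce that a ring of multiplicative invariants over $\ZZ$ is Cohen--Macaulay exactly when the group is generated by bireflections, which answers a question of Lorenz.
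\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$ and a subgroup $G \le \sym_{n}$, and let $G$ permute the variables of $S \coloneqq k[x_{1}, \ldots, x_{n}]$. Write $\fm$ and $\fn$ for the homogeneous maximal ideals of $S$ and $S^{G}$. The Hilbert series of $S^{G}$ does not depend on $k$, but the local cohomology modules $H^{i}_{\fn}(S^{G})$ do.

Following work of Goel, Jeffries, and Singh \cite{GJS}, Maithani \cite{Maithani} described this dependence for $i = n$. The modules $H^{n}_{\fn}(S^{G})$ and $H^{n}_{\fm}(S)^{G}$ have the same Hilbert function, independent of $k$, when $\chr(k) \neq 2$; in characteristic two, their Hilbert functions differ by a shift. The same paper determines the canonical module, the $a$-invariant, and when $S^{G}$ is quasi-Gorenstein. It also shows that $S^{G}$ is a direct summand of $S$ in characteristic $p$, equivalently $F$-regular, if and only if the transpositions in $G$ generate a subgroup of index prime to $p$. (This gave the Shank--Wehlau conjecture for permutation groups; a proof of the full conjecture has since been given by Chen \cite{Chen}.)

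Less is known about the modules with $i < n$, which govern the depth. The depth was computed by Ellingsrud and Skjelbred \cite{ES} for cyclic $p$-groups, and by Kemper \cite{Kemper} for permutation groups of order not divisible by $p^{2}$; see also \cite{FKS}. Blum-Smith and Marques \cite{BSM} proved that $S^{G}$ is Cohen--Macaulay for \emph{all} fields $k$ if and only if $G$ is generated by its bireflections, that is, by transpositions, double transpositions, and $3$-cycles. For an individual prime $p$, it follows that $S^{G}$ is Cohen--Macaulay if the bireflections generate a subgroup of index prime to $p$. Campbell and Wehlau \cite{CW} gave an algorithm that finds the primes at which a given group fails to have Cohen--Macaulay invariants.

We compute $H^{i}_{\fn}(S^{G})$ for all $i$, and use the answer to decide the Cohen--Macaulay and $F$-rational properties for every $G$ and every $p$ in group-theoretic terms. The statement needs some notation. Let $\Aff$ be the group of permutations $t \mapsto ut + v$ of $\FF_{p}$. For $p$ odd, let $\Aff^{+}$ be the subgroup of index two in which $u$ is a square. For a permutation group $X$, let $X^{(2)}$ denote $X$ acting diagonally on two copies of its underlying set. A \emph{copy} of $X$ in $G$ is a subgroup that acts as $X$ on some subset of $\{1, \ldots, n\}$, suitably labelled, and fixes the other points.

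\begin{thm*}
Let $G \le \sym_{n}$, and for $a \in \ZZ^{n}$, let $G_{a}$ be its stabiliser.
\begin{enumerate}[label=(\arabic*)]
\item For every noetherian ring $A$ and every $i$, there is an isomorphism of graded $A$-modules
\[
H^{i}_{\fn}\big(A[x_{1}, \ldots, x_{n}]^{G}\big) \;\cong\; \bigoplus_{a \in \ZZ_{>0}^{n}/G} H^{i}_{c}(\RR^{n}/G_{a}; A).
\]
Here $\fn$ is the ideal generated by the invariants of positive degree, $H_{c}$ is cohomology with compact support, and the summand indexed by $a$ lies in degree $-(a_{1} + \cdots + a_{n})$.
\end{enumerate}
Suppose that $\chr(k) = p > 0$.
\begin{enumerate}[label=(\arabic*), resume]
\item If $p \le 3$, then $S^{G}$ is Cohen--Macaulay if and only if the bireflections in $G$ generate a subgroup of index prime to $p$.
\item If $p \ge 5$, then $S^{G}$ is Cohen--Macaulay if and only if $G$ has a subgroup of index prime to $p$ that is a direct product, with disjoint supports, of copies of groups from the list
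\[
\alt_{m}, \qquad \sym_{m}^{(2)}, \qquad \Aff^{+}, \qquad \Aff^{(2)}.
\]
\item The ring $S^{G}$ is $F$-rational if and only if the copies of $\Aff$ in $G$ generate a subgroup of index prime to $p$.
\end{enumerate}
Now let $G$ be any finite subgroup of $\GL_{n}(\ZZ)$, acting on Laurent monomials.
\begin{enumerate}[label=(\arabic*), resume]
\item The ring $\ZZ[x_{1}^{\pm 1}, \ldots, x_{n}^{\pm 1}]^{G}$ is Cohen--Macaulay if and only if $G$ is generated by bireflections, i.e., by elements $\sigma$ with $\rank(1 - \sigma) \le 2$.
\end{enumerate}
\end{thm*}

These are, in order, Theorem~\ref{thm:formula}, Theorem~\ref{thm:CM-small}, Theorem~\ref{thm:CM-large}, Theorem~\ref{thm:F-rational}, and Theorem~\ref{thm:multiplicative}.

The case $i = n$ of (1) recovers the comparison of Hilbert functions in \cite{Maithani}; see Remark~\ref{rem:recover}. The other cases express the depth of $S^{G}$ through the cohomology of finitely many finite cell complexes. We do not have a closed group-theoretic expression for the depth in general, but we obtain one for multisymmetric polynomials in Corollary~\ref{cor:multisymmetric}. Statement (1) also yields the converse of a theorem of Reiner \cite[Theorem A.1]{Hersh}, which builds on \cite{GS} and deduces the Cohen--Macaulay property of $S^{G}$ from that of a Stanley--Reisner ring.

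Together with the quasi-Gorenstein criterion of \cite{Maithani}, statements (2) and (3) decide when $S^{G}$ is Gorenstein. For instance, in characteristic two this happens exactly when the bireflections generate a subgroup of odd index. Hashimoto \cite{Hashimoto} showed that the invariant ring of $\Aff$ is $F$-rational but not $F$-regular for $p \ge 5$. By (4), every permutation group with this behaviour is built from that example, and there are none for $p \le 3$.

In the setting of (5), Lorenz \cite{Lorenz} proved that if the invariant ring is Cohen--Macaulay, then each stabiliser is perfect modulo its bireflections. He asked whether the stabilisers must be generated by bireflections. Theorem~\ref{thm:multiplicative} shows that they must, and that the converse holds.

Our methods have several sources. Statement (1) is modelled on Hochster's formula for Stanley--Reisner rings, and its proof uses a barycentric subdivision of the usual complex for the local cohomology of a semigroup ring; see \cite[\S5.3, \S6.3]{BH}. The use of Lange's theorem \cite{Lange1} to obtain Cohen--Macaulay invariant rings is due to \cite{BSM}. In the other direction, we pass to a minimal stabiliser, as in \cite{BSM, Lorenz}, and study the action of a quotient group on a quotient of a sphere. The latter step is a mod $p$ version of an argument of Lange \cite{Lange2}.

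\section{Preliminaries}

Throughout, $V$ is a real vector space of dimension $n \ge 1$, and $G \le \GL(V)$ is a finite group; we fix an invariant inner product. For $G \le \sym_{n}$, we take $V = \RR^{n}$. The letter $p$ denotes a prime.

\subsection{Parabolic subgroups}

A subgroup of $G$ is \emph{parabolic} if it is the stabiliser $G_{v}$ of some $v \in V$. The pointwise stabiliser of a subspace is the stabiliser of a general vector in it, and so is parabolic. Consequently, a parabolic subgroup of a parabolic subgroup is parabolic. For $G \le \sym_{n}$, the parabolic subgroups are the stabilisers of monomials.

We write $\ell(G)$ for the codimension of $V^{G}$. For a permutation group, this is $n$ minus the number of orbits.

\subsection{Orbit spaces}

Suppose a finite group $H$ acts on a finite simplicial pair $(X, Z)$, and that an element preserving a simplex fixes it pointwise. Then the $H$-invariant cochains of $(X, Z)$ are the cellular cochains of $(X/H, Z/H)$, for any coefficient ring.

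Let $\ell = \ell(G)$, and let $\Sigma$ be the unit sphere in $(V^{G})^{\perp}$. For $H \le G$, the space $V/H$ is the product of $\RR^{n - \ell}$ with the open cone on $\Sigma/H$. Thus
\begin{equation} \label{eq:sphere}
H^{i}_{c}(V/H; A) \cong \widetilde{H}^{\,i - (n - \ell) - 1}(\Sigma/H; A).
\end{equation}
The image $\bar{v} \in V/G$ of a vector $v$ has a conical neighbourhood homeomorphic to $V/G_{v}$, and so
\begin{equation} \label{eq:local}
H^{i}(V/G, \, V/G \setminus \{\bar{v}\}; A) \cong H^{i}_{c}(V/G_{v}; A).
\end{equation}

\begin{thm}[Lange \cite{Lange1}; see also {\cite[\S2.2]{Lange2}}] \label{thm:Lange}
If $G$ is generated by bireflections, then $V/G$ is homeomorphic to $\RR^{n}$ or to a closed half-space, and the quotient of the unit sphere of $V$ is homeomorphic to a sphere or to a closed ball.
\end{thm}

\subsection{Group cohomology}

Let $Q$ be a finite group with a Sylow $p$-subgroup $P$ of order $p$. Put $d(Q) \coloneqq [N_{Q}(P) : C_{Q}(P)]$, a divisor of $p - 1$. By Swan \cite{Swan}, we have $H^{*}(Q, \FF_{p}) = H^{*}(P, \FF_{p})^{N_{Q}(P)}$. The $u$-th power automorphism of $P$ acts on the lines $H^{2j-1}(P, \FF_{p})$ and $H^{2j}(P, \FF_{p})$ by $u^{j}$. Hence
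\begin{equation} \label{eq:first-degree}
\min\{j > 0 : H^{j}(Q, \FF_{p}) \neq 0\} = 2d(Q) - 1.
\end{equation}

\subsection{Primitive groups}

We write $\sym_{\Omega}$ and $\alt_{\Omega}$ for the symmetric and alternating groups on a set $\Omega$. The \emph{support} of a permutation group is the set of points that it moves. A \emph{double $p$-cycle} is a product of two disjoint $p$-cycles. We need two classical results of Jordan and Manning.

\begin{thm}[{\cite[Theorems 13.9 and 13.10]{Wielandt}}] \label{thm:Jordan}
Let $X$ be a primitive group of degree $m$ that does not contain $\alt_{m}$.
\begin{enumerate}[label=(\arabic*), nosep]
\item If $X$ contains a $p$-cycle, then $m \le p + 2$.
\item If $p \ge 5$ and $X$ contains a double $p$-cycle, then $m < 3p$.
\end{enumerate}
\end{thm}

\section{Local cohomology of invariants} \label{sec:formula}

In this section, $L \subset V$ is a $G$-stable lattice of rank $n$, and $C \subset V$ is a $G$-stable pointed rational polyhedral cone with nonempty interior $C^{\circ}$. Let $A$ be a noetherian ring, and let $S \coloneqq A[C \cap L]$ be the semigroup ring, with monomials $x^{a}$. We grade $S$ by a $G$-invariant linear form $\deg \colon L \to \ZZ$ that is positive on $C \setminus \{0\}$. The ring $S^{G}$ is noetherian, and we let $\fn$ be its irrelevant ideal. Permutation actions on a polynomial ring are the case $L = \ZZ^{n}$ and $C = \RR_{\ge 0}^{n}$.

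The polytope $\Pi \coloneqq \{v \in C : \deg v = 1\}$ has a $G$-fixed point $v_{0}$ in its relative interior $\Pi^{\circ}$. Rescaling radially about $v_{0}$ gives a $G$-equivariant homeomorphism
\begin{equation} \label{eq:radial}
\Pi^{\circ} \times \RR \cong V.
\end{equation}

For each facet of $C$, choose a linear form $\lambda$ that vanishes on it and is positive on $C^{\circ}$; we call these the \emph{facet forms}. For a face $F$ of $C$, let $S_{F} \subset A[L]$ be the span of those $x^{a}$ such that $\lambda(a) \ge 0$ for every facet form $\lambda$ vanishing on $F$. This is an $S$-module that grows with $F$, and $S_{\{0\}} = S$. If $u \in F \cap L$, then $x^{u}$ acts bijectively on $S_{F}$.

A \emph{flag} of length $m \ge 0$ is a chain $\gamma = (F_{1} \subsetneq \cdots \subsetneq F_{m})$ of nonzero faces. Put $F(\gamma) \coloneqq F_{m}$, with $F(\gamma) \coloneqq \{0\}$ when $m = 0$. The flags of length $m \ge 1$ are the $(m-1)$-simplices of the barycentric subdivision of $\Pi$. An element of $G$ that preserves a flag preserves each of its faces, as they have distinct dimensions. Define a complex $K$ by
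\[
K^{m} \coloneqq \prod_{\gamma \text{ of length } m} S_{F(\gamma)},
\qquad
(df)(F_{1}, \ldots, F_{m+1}) \coloneqq \sum_{j = 1}^{m+1} (-1)^{j-1} f(F_{1}, \ldots, \widehat{F_{j}}, \ldots, F_{m+1}).
\]
It is a complex of $L$-graded $S$-modules, on which $G$ acts by $(\sigma f)(\gamma) = \sigma(f(\sigma^{-1} \gamma))$. Let $K_{a}$ be its component of degree $a \in L$. We identify $K_{a}$ with the $A$-valued functions on the flags $\gamma$ satisfying $x^{a} \in S_{F(\gamma)}$.

\begin{lem} \label{lem:components}
Let $a \in L$ and $H \le G_{a}$. If $-a \in C^{\circ}$, then $H^{i}((K_{a})^{H}) \cong H^{i}_{c}(V/H; A)$. Otherwise, $(K_{a})^{H}$ is exact.
\end{lem}
\begin{proof}
The space $\Pi/H$ is contractible, since $\Pi$ is star-shaped about $v_{0}$. If $a \in C$, then every flag occurs in $K_{a}$. Thus $(K_{a})^{H}$ is a shift of the augmented cochain complex of $\Pi/H$, and is exact.

Suppose that $a \notin C$, and let $Z$ be the union of the facets whose forms are negative on $a$. The flags occurring in $K_{a}$ are those with $F(\gamma) \not\subset Z$. Therefore
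\[
H^{i}((K_{a})^{H}) \cong H^{i-1}(\Pi/H, \, (\Pi \cap Z)/H; A).
\]
If $-a \in C^{\circ}$, then $\Pi \cap Z$ is the boundary of $\Pi$. The right side is then $H^{i-1}_{c}(\Pi^{\circ}/H; A)$, which is $H^{i}_{c}(V/H; A)$ by \eqref{eq:radial}.

In the remaining case, it suffices to show that $Z \setminus \{0\}$, and hence $\Pi \cap Z$, is $H$-equivariantly contractible. Let $\overline{C}$ be the image of $C$ in $V/\RR a$, and set
\[
\tau(v) \coloneqq \min\{\lambda(v)/\md{\lambda(a)} : \lambda \text{ a facet form with } \lambda(a) < 0\}.
\]
The continuous map $v \mapsto v + \tau(v) a$ is constant on cosets of $\RR a$, sends $C$ into $Z$, and is the identity on $Z$. So the projection $Z \to \overline{C}$ is an $H$-equivariant homeomorphism. Since $-a \notin C^{\circ}$, some facet form is nonnegative on $a$. Adding to it a nonnegative multiple of one that is negative on $a$, we obtain a linear form on $V/\RR a$ that is nonnegative on $\overline{C}$ and positive at the image of $v_{0}$. It follows that $\overline{C} \setminus \{0\}$ is star-shaped about this image, which is fixed by $H$.
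\end{proof}

The components $K_{a}$ with $-a \notin C^{\circ}$ sum to a $G$-stable subcomplex of $S$-modules $K' \subset K$. Set $D \coloneqq K/K'$.

\begin{thm} \label{thm:formula}
There are isomorphisms of graded $S^{G}$-modules $H^{i}_{\fn}(S^{G}) \cong H^{i}(D^{G})$, compatible with passage to subgroups of $G$. In particular,
\[
H^{i}_{\fn}(S^{G}) \cong \bigoplus_{a \in (C^{\circ} \cap L)/G} H^{i}_{c}(V/G_{a}; A)
\]
as graded $A$-modules, where the summand indexed by $a$ lies in degree $-\deg a$.
\end{thm}
\begin{proof}
For $m \ge 1$, the module $(K^{m})^{G}$ is a direct sum of modules $M = (S_{F(\gamma)})^{H}$, where $H$ is the stabiliser of a nonempty flag $\gamma$. Choose a nonzero $H$-fixed element $u \in F(\gamma) \cap L$. Then $M$ is an $S^{H}$-module on which $x^{u} \in S^{H}$ acts bijectively. A power of $x^{u}$ lies in $\fn S^{H}$, because $x^{u}$ is a root of $\prod_{\sigma \in G}(T - x^{\sigma u})$. Thus $x^{u}$ acts both bijectively and locally nilpotently on each $H^{i}_{\fn}(M)$, and these modules vanish. Since $(K^{0})^{G} = S^{G}$, the projection $K^{G} \to S^{G}$ induces an isomorphism
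\[
\mathbf{R}\Gamma_{\fn}(K^{G}) \cong \mathbf{R}\Gamma_{\fn}(S^{G}).
\]

Next, we have $K^{G} \cong \bigoplus_{a \in L/G} (K_{a})^{G_{a}}$ as complexes of $A$-modules, and $K^{G} \to D^{G}$ is the projection onto the summands with $-a \in C^{\circ}$. By Lemma~\ref{lem:components}, this map is a quasi-isomorphism. The terms of $D^{G}$ live in negative degrees, so they are $\fn$-torsion. Hence
\[
\mathbf{R}\Gamma_{\fn}(K^{G}) \cong \mathbf{R}\Gamma_{\fn}(D^{G}) \cong D^{G}.
\]
All the maps used are graded and $S^{G}$-linear, and they commute with the inclusions into the invariants of a subgroup. The direct sum decomposition follows from Lemma~\ref{lem:components}.
\end{proof}

Every parabolic subgroup $H$ equals $G_{a}$ for some $a \in C^{\circ} \cap L$. Indeed, $V^{H}$ is a rational subspace containing $v_{0}$, and we may take $a$ to be a multiple of a general rational point of $V^{H}$ near $v_{0}$. This gives:

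\begin{cor} \label{cor:depth}
If $A = k$ is a field, then
\[
\depth S^{G} = \min\{i : H^{i}_{c}(V/H; k) \neq 0 \text{ for some parabolic subgroup } H \le G\}. \qed
\]
\end{cor}

Accordingly, we say that $G$ is \emph{$p$-CM} if $H^{i}_{c}(V/H; \FF_{p}) = 0$ for all $i < n$ and all parabolic subgroups $H \le G$. Over a field of characteristic $p$, the ring $S^{G}$ is Cohen--Macaulay if and only if $G$ is $p$-CM.

\begin{lem} \label{lem:basic}
The following groups are $p$-CM:
\begin{enumerate}[label=(\arabic*), nosep]
\item parabolic subgroups of $p$-CM groups;
\item groups generated by bireflections;
\item permutation groups having a $p$-CM subgroup of index prime to $p$;
\item direct products of $p$-CM permutation groups with disjoint supports.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate from the definition, and (2) follows from Theorem~\ref{thm:Lange} and \eqref{eq:local}. In (3), the relative transfer makes $S^{G}$ a direct summand of a finite Cohen--Macaulay extension. In (4), the invariant ring is a tensor product of Cohen--Macaulay $k$-algebras.
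\end{proof}

\section{Top local cohomology and depth}

From here until the end of Section~\ref{sec:F-rational}, the group $G \le \sym_{n}$ permutes the variables of a polynomial ring $S$. We first make Theorem~\ref{thm:formula} explicit for $i = n$.

\begin{prop} \label{prop:top}
For $H \le \sym_{n}$, we have
\[
H^{n}_{c}(\RR^{n}/H; A) \cong
\begin{cases}
A & \text{if } H \le \alt_{n}, \\
0 & \text{if $H$ contains a transposition}, \\
A/2A & \text{otherwise}.
\end{cases}
\]
The map to $H^{n}_{c}(\RR^{n}; A) \cong A$ induced by the inclusion of invariant cochains sends a generator to $\sum_{\sigma \in H} \sign(\sigma)$.
\end{prop}
\begin{proof}
We compute with $(K_{a})^{H}$ for $a = (-1, \ldots, -1)$. Its flags are the chains of nonempty subsets of $\{1, \ldots, n\}$ that end in the whole set. Those of length $n$ correspond to elements $w \in \sym_{n}$, via $F_{j} = w\{1, \ldots, j\}$. So the top term has as a basis the indicator functions $[Hw]$ of the cosets.

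A flag of length $n - 1$ refines to exactly two flags, $w$ and $ws$, where $s$ is an adjacent transposition. The coboundary of the indicator function of its orbit is, up to sign, the indicator function of $Hw \cup Hws$. The relations in cohomology are therefore $[Hw] = -[Hws]$ if $wsw^{-1} \notin H$, and $[Hw] = 0$ if $wsw^{-1} \in H$. Thus $[H]$ generates. It is zero if $H$ contains a transposition; otherwise, its annihilator is generated by the elements $1 - \sign(\sigma)$ for $\sigma \in H$. Its image is $\sum_{\sigma \in H} [\sigma] = \sum_{\sigma \in H} \sign(\sigma) [1]$.
\end{proof}

\begin{rem} \label{rem:recover}
Let $A = k$ be a field. The module $H^{n}_{\fm}(S)$ has a basis indexed by $\ZZ_{>0}^{n}$, on which $\sigma$ acts as a permutation times $\sign(\sigma)$. If $\chr(k) \neq 2$, then both $H^{n}_{\fm}(S)^{G}$ and $H^{n}_{\fn}(S^{G})$ have bases indexed by the orbits of those $a$ with $G_{a} \le \alt_{n}$.

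If $\chr(k) = 2$, the first module counts all orbits, and the second counts those for which $G_{a}$ has no transposition. The latter condition says that $a$ has distinct entries on each orbit of the subgroup generated by the transpositions in $G$. Subtracting $0, 1, 2, \ldots$ from these entries, taken in increasing order, is a bijection between the two sets of orbits. It lowers $\deg a$ by the number of transpositions in $G$, which is the shift found in \cite{Maithani}.
\end{rem}

Let $\Delta$ be the barycentric subdivision of the simplex $\Pi$. The quotient $\Delta/G$ is a boolean complex, and so has a Stanley--Reisner ring $k[\Delta/G]$; see \cite[\S2.2]{BSM}. The ``if'' direction below is Reiner's theorem.

\begin{cor}
The ring $S^{G}$ is Cohen--Macaulay if and only if $k[\Delta/G]$ is.
\end{cor}
\begin{proof}
By results of Reisner, Munkres, Stanley, and Duval, recalled in \cite[\S2.2]{BSM}, the ring $k[\Delta/G]$ is Cohen--Macaulay if and only if the reduced homology and all the local homology groups of $\Pi/G$ over $k$ vanish in degrees below $n - 1$. The space $\Pi/G$ is contractible. If $v$ is a boundary point of $\Pi$, then the intersection of $\Pi$ with a small punctured ball about $v$ is star-shaped about a $G_{v}$-fixed interior point, so the local homology at the image of $v$ vanishes. If $v \in \Pi^{\circ}$, then the local homology in degree $i$ is dual to $H^{i+1}_{c}(\RR^{n}/G_{v}; k)$. Every parabolic subgroup occurs as such a $G_{v}$, so Corollary~\ref{cor:depth} applies.
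\end{proof}

The next formula includes the multisymmetric polynomials with $m \ge 2p$, where $p^{2}$ divides the order of the group and the formula of \cite{Kemper} does not apply.

\begin{cor} \label{cor:multisymmetric}
Let $\chr(k) = p$, and let $\sym_{m}$ act diagonally on $d \ge 2$ sets of $m$ variables. Then
\[
\depth S^{\sym_{m}} = 2m + (d - 2) s_{p}(m),
\]
where $s_{p}(m)$ is the sum of the digits of $m$ in base $p$.
\end{cor}
\begin{proof}
For $d = 2$, the group is generated by bireflections. Let $d \ge 3$. We use the known cohomology of symmetric products of spheres \cite{Dold, Nakaoka, Milgram}. Give $H^{*}_{c}(\RR^{dm}/\sym_{m}; \FF_{p})$ weight $m$. The direct sum of these spaces over all $m \ge 0$ is isomorphic, preserving degree and weight, to $H^{*}(K(\ZZ, d); \FF_{p})$. The latter is the free graded-commutative algebra (polynomial if $p = 2$) on the classes $\theta \iota$, where $\iota$ has degree $d$, and $\theta$ is an admissible Steenrod monomial of excess less than $d$ that does not end in a Bockstein. The class $\theta \iota$ has weight $p^{j}$ if $\theta$ involves $j$ reduced powers, or $j$ squares when $p = 2$.

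By admissibility, a generator of weight $p^{j}$ has degree at least $2p^{j} + d - 2$. Equality holds for $\theta = P^{p^{j-1}} \cdots P^{p} P^{1}$, where $P^{i}$ means $\mathrm{Sq}^{2i}$ if $p = 2$; this monomial has excess at most two, so it does give a generator.

The parabolic subgroups of $\sym_{m}$ are the Young subgroups $\prod \sym_{m_{i}}$. By the K\"unneth formula, each degree in which one of them has cohomology is the sum of the degrees of some $r$ generators whose weights add up to $m$. This sum is at least $2m + (d - 2) r$, and $r \ge s_{p}(m)$. The bound is attained by taking the $m_{i}$ to be the $s_{p}(m)$ powers of $p$ in the base $p$ expansion of $m$.
\end{proof}

\section{Groups generated by affine subgroups}

This section is purely group-theoretic, and we assume that $p \ge 5$. Call a permutation group \emph{standard} if it is a direct product, with disjoint supports, of copies of groups of the form $\alt_{m}$, $\sym_{m}^{(2)}$, $\Aff^{+}$, and $\Aff^{(2)}$. The empty product is allowed. We shall repeatedly use that each of $\Aff$, $\Aff^{+}$, and $\Aff^{(2)}$ has the same orbits as any of its elements of order $p$. Note also that $\Aff$ contains an odd permutation, namely a $(p-1)$-cycle.

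\begin{lem} \label{lem:p-cycles}
Let $M$ be the subgroup generated by the $p$-cycles in $G$, and let $\Omega_{1}, \ldots, \Omega_{r}$ be its orbits of size greater than one.
\begin{enumerate}[label=(\arabic*), nosep]
\item We have $M = \prod M_{i}$ with $M_{i} \le \sym_{\Omega_{i}}$, and for each $i$, either $M_{i} = \alt_{\Omega_{i}}$ or $\md{\Omega_{i}} \le p + 2$.
\item A double $p$-cycle in $G$ either lies in $M$ or fixes every $\Omega_{i}$ pointwise.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M_{i}$ be generated by the $p$-cycles supported in $\Omega_{i}$. A $p$-cycle cannot move a block of size at least two, as it would then move at least $2p$ points. So the transitive group $M_{i}$ is primitive, and (1) follows from Theorem~\ref{thm:Jordan}. In both cases, $M_{i}$ has index prime to $p$ in $\sym_{\Omega_{i}}$.

A double $p$-cycle $g \in G$ permutes the sets $\Omega_{i}$, and it preserves each of them because $p^{2} > 2p$. Suppose that its restriction $g_{i}$ to $\Omega_{i}$ is nontrivial. Then $g_{i}$ is a $p$-element of $\sym_{\Omega_{i}}$ normalising $M_{i}$, and so $g_{i} \in M_{i}$. The element $g g_{i}^{-1} \in G$ is trivial or a $p$-cycle, whence $g \in M$.
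\end{proof}

\begin{lem} \label{lem:transitive}
Let $X \le \sym_{\Omega}$ be a transitive group generated by copies of $\Aff$ and $\Aff^{(2)}$, including at least one copy of $\Aff$. Then $X = \sym_{\Omega}$ or $\md{\Omega} \le p + 2$. In either case, a normal subgroup of $X$ of order divisible by $p$ contains every $p$-cycle in $X$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:p-cycles} to $X$. The set $\Omega_{1}$ is preserved by all $p$-cycles and double $p$-cycles in $X$, hence by the given generating subgroups. So $\Omega_{1} = \Omega$. Since $X$ contains an odd permutation, the first assertion follows. For the second, a nontrivial normal subgroup of $\sym_{\Omega}$ contains $\alt_{\Omega}$; and if $\md{\Omega} \le p + 2$, then the Sylow $p$-subgroups of $X$ have order $p$.
\end{proof}

\begin{lem} \label{lem:double}
Suppose that $X \le \sym_{n}$ is generated by copies of $\Aff^{(2)}$ and contains no $p$-cycle. Then $X$ has a standard subgroup of index prime to $p$.
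\end{lem}
\begin{proof}
In this proof, $E$ always denotes a copy of $\Aff^{(2)}$ in $X$. The support of $E$ meets one or two orbits of $X$; call this set of orbits the \emph{type} of $E$. The copies of a given type generate a normal subgroup of $X$.

We claim that distinct types are disjoint. If not, there is a type $\{\Omega, \Omega'\}$ with $\Omega \neq \Omega'$, and a second type containing $\Omega$ but not $\Omega'$. Let $E$ be of the first type, and let $Y$ be the normal subgroup belonging to the second. The restriction $E|_{\Omega}$ is a copy of $\Aff$; let $c$ be a $p$-cycle in it. Lemma~\ref{lem:transitive}, applied to $X|_{\Omega}$, provides $y \in Y$ with $y|_{\Omega} = c$. Choose $e \in E$ whose restriction does not commute with $c$. The commutator $[e, y]$ is trivial outside $\Omega$, and is a nontrivial power of $c$ on $\Omega$. This is a $p$-cycle in $X$, a contradiction.

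Thus $X$ is a direct product, with disjoint supports, indexed by the types, and we may assume that there is just one type. We may also assume that $p^{2}$ divides $\md{X}$, since otherwise any $E$ has index prime to $p$.

\emph{Case 1: the type consists of two orbits $\Omega$ and $\Omega'$.} The kernel of the action on $\Omega'$ is a normal subgroup of $X|_{\Omega}$ without $p$-cycles. By Lemma~\ref{lem:transitive}, its order is prime to $p$, and the same holds with the orbits exchanged. So both restrictions of $X$ have order divisible by $p^{2}$, and both orbits have at least $2p \ge 10$ points. By Lemma~\ref{lem:transitive} again, both restrictions are full symmetric groups, and so both kernels are trivial. Hence $X$ is the graph of an isomorphism $\sym_{\Omega} \cong \sym_{\Omega'}$. As $\md{\Omega} > 6$, this isomorphism comes from a bijection, and $X$ is a copy of $\sym_{m}^{(2)}$.

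\emph{Case 2: the type consists of one orbit $\Omega$.} If $\md{\Omega} < 3p$, then $X$ contains a Sylow $p$-subgroup of $\sym_{\Omega}$, and hence a $p$-cycle. So $\md{\Omega} \ge 3p$, and $X$ is imprimitive by Theorem~\ref{thm:Jordan}. Fix a nontrivial system of $m$ blocks. By transitivity, some $E$ moves a block, and therefore so does a double $p$-cycle in $E$. This element moves all the points of at least $p$ blocks, so the blocks have size two.

The kernel of the action on the blocks is now a $2$-group, so every double $p$-cycle in $X$ moves a block. It follows that the support of every $E$ is a union of $p$ blocks, and that each of its two nontrivial orbits meets each of these blocks once. In particular, $E$ acts on the blocks as a copy of $\Aff$. Since $p^{2}$ divides $\md{X}$, we have $m \ge 2p$, and $X$ induces $\sym_{m}$ on the blocks by Lemma~\ref{lem:transitive}.

We may therefore choose conjugates $E$ and $E'$ whose supports share exactly one block. The group $\langle E, E' \rangle$ has two nontrivial orbits, each meeting each of the $2p - 1$ blocks in its support once, so it acts diagonally. Since $2p - 1 > p + 2$, Lemma~\ref{lem:transitive} shows that it is a copy of $\sym_{2p-1}^{(2)}$. Thus $X$ contains a double transposition that exchanges two blocks. By conjugating, we find for each $i < m$ a double transposition $\tau_{i} \in X$ exchanging the $i$-th and $(i+1)$-st blocks. Label the blocks $\{y_{i}, z_{i}\}$ successively so that $\tau_{i} = (y_{i}, y_{i+1})(z_{i}, z_{i+1})$. The $\tau_{i}$ generate a copy of $\sym_{m}^{(2)}$ whose index in $X$ is a power of two.
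\end{proof}

\begin{prop} \label{prop:standard}
Suppose that every $p$-cycle in $G$ lies in a copy of $\Aff^{+}$ in $G$. Let $N$ be the subgroup generated by the copies of $\Aff^{+}$ and $\Aff^{(2)}$ in $G$. Then $N$ has a standard subgroup of index prime to $p$.
\end{prop}
\begin{proof}
In the notation of Lemma~\ref{lem:p-cycles}, each of the generating subgroups either lies in $\prod \sym_{\Omega_{i}}$ or fixes every $\Omega_{i}$ pointwise. So $N = N' \times N''$ with disjoint supports, where $M \le N' \le \prod \sym_{\Omega_{i}}$, and Lemma~\ref{lem:double} applies to $N''$. If $\md{\Omega_{i}} > p + 2$, let $E_{i} \coloneqq \alt_{\Omega_{i}}$; otherwise, let $E_{i}$ be a copy of $\Aff^{+}$ in $G$ supported in $\Omega_{i}$. Then $\prod E_{i}$ is a standard subgroup of $N'$, and it has index prime to $p$ even in $\prod \sym_{\Omega_{i}}$.
\end{proof}

\section{The Cohen--Macaulay property}

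The prime $p$ is again arbitrary. The first lemma converts the topological condition of Section~\ref{sec:formula} into group cohomology. It holds for every finite $G \le \GL(V)$.

\begin{lem} \label{lem:sphere}
Let $N$ be a normal subgroup of $G$ that is $p$-CM. Suppose that $HN/N$ has order prime to $p$ for every proper parabolic subgroup $H$ of $G$. Then $H^{i}_{c}(V/G; \FF_{p}) = 0$ for all $i < n$ if and only if $H^{j}(G/N, \FF_{p}) = 0$ for $0 < j < \ell(G) - 1$.
\end{lem}
\begin{proof}
Let $\ell$ and $\Sigma$ be as in \eqref{eq:sphere}. If $\ell \le 1$, then both conditions hold, so let $\ell \ge 2$. Put $Q \coloneqq G/N$ and $Y \coloneqq \Sigma/N$, and take all cohomology over $\FF_{p}$. As $N$ is $p$-CM, \eqref{eq:sphere} gives $\widetilde{H}^{j}(Y) = 0$ for $j < \ell - 1$. The spectral sequence $H^{s}(Q, H^{t}(Y)) \Rightarrow H^{s+t}_{Q}(Y)$ then shows that $H^{j}_{Q}(Y) \cong H^{j}(Q)$ for $j < \ell - 1$.

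The stabilisers for the action of $Q$ on $Y$ are the groups $G_{v}N/N$ with $v \in \Sigma$. These have order prime to $p$, since $G_{v} \neq G$. Hence $H^{*}_{Q}(Y) \cong H^{*}(Y/Q) = H^{*}(\Sigma/G)$; see \cite[\S VII.7]{Brown}. Now apply \eqref{eq:sphere} with $H = G$.
\end{proof}

For permutation groups, the hypothesis of this lemma is very restrictive.

\begin{prop} \label{prop:key}
In Lemma~\ref{lem:sphere}, suppose further that $G \le \sym_{n}$ and that $p$ divides $\md{G/N}$. Then:
\begin{enumerate}[label=(\arabic*), nosep]
\item every $p$-element of $G \setminus N$ has the same orbits as $G$;
\item the Sylow $p$-subgroups of $G/N$ have order $p$;
\item we have $H^{i}_{c}(\RR^{n}/G; \FF_{p}) = 0$ for all $i < n$ if and only if $\ell(G) \le 2 d(G/N)$.
\end{enumerate}
\end{prop}
\begin{proof}
A subgroup with more orbits than $G$ fixes a vector outside $V^{G}$, and so lies in a proper parabolic subgroup. If it is a $p$-group, it must therefore lie in $N$. This proves (1), and shows that a Sylow $p$-subgroup $P$ of $G$ is transitive on some orbit $\Omega$ of size greater than one. Choose a maximal subgroup $P_{0} < P$ containing the stabiliser in $P$ of a point of $\Omega$. Then $P_{0}$ is intransitive on $\Omega$, so $P_{0} \le N$. As $[P : P_{0}] = p$, we obtain (2). Part (3) follows from Lemma~\ref{lem:sphere} and \eqref{eq:first-degree}.
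\end{proof}

We first take $N = 1$. The groups that arise have order not divisible by $p^{2}$, so the next two corollaries could also be approached through \cite{Kemper}.

\begin{cor} \label{cor:standard-CM}
For $p \ge 5$, standard groups are $p$-CM.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:basic}, it is enough to treat $G = \Aff^{+}$ and $G = \Aff^{(2)}$. An element of order $p$ has the same fixed space as $G$, so each proper parabolic subgroup $H$ has order prime to $p$. For such $H$, we have $H^{*}_{c}(V/H; \FF_{p}) = H^{*}_{c}(V; \FF_{p})^{H}$, which vanishes below degree $n$. For $G$ itself, Proposition~\ref{prop:key} applies, since $\ell(G) = 2d(G)$ in both cases.
\end{proof}

We say that a double $p$-cycle \emph{splits} in $G$ if both of its cycles belong to $G$. For $g \in G$, let $G(g)$ be the parabolic subgroup consisting of the elements of $G$ that preserve every orbit of $g$.

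\begin{cor} \label{cor:local}
Let $p$ be odd, let $G$ be $p$-CM, and let $g \in G$ be a $p$-cycle or a double $p$-cycle that does not split. Then $\langle g \rangle$ is a Sylow $p$-subgroup of $G(g)$. Its normaliser in $G(g)$ is a copy of $\Aff^{+}$ or $\Aff$ in the first case, and a copy of $\Aff^{(2)}$ in the second.
\end{cor}
\begin{proof}
The group $H \coloneqq G(g)$ is contained in $\sym_{p}$ or in $\sym_{p} \times \sym_{p}$, respectively. A $p$-subgroup of $H$ containing $g$ lies in the group generated by the cycles of $g$, so it equals $\langle g \rangle$. Thus all elements of order $p$ in $H$ have the same orbits as $H$, and the proper parabolic subgroups of $H$ have order prime to $p$. Since $H$ is $p$-CM, Proposition~\ref{prop:key} gives $\ell(H) \le 2d(H)$.

Label each cycle by $\FF_{p}$ so that $g$ acts as $t \mapsto t + 1$. In the first case, the normaliser is a subgroup of $\Aff$ of order $p \, d(H) \ge p(p-1)/2$, as required. In the second case, $d(H) = p - 1$. The normaliser consists of pairs $(t \mapsto ut + v_{1}, \ t \mapsto ut + v_{2})$, and those with $u = 1$ form $\langle g \rangle$. So it is generated by $g$ and a pair in which $u$ is a primitive root. That pair fixes one point of each cycle. After translating the labels, we may take $v_{1} = v_{2} = 0$, and the normaliser is then $\Aff^{(2)}$.
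\end{proof}

Allowing $N$ to be nontrivial gives control of the index.

\begin{prop} \label{prop:generation}
Let $\mathcal{X}$ be a family of subgroups of $\sym_{n}$ that is closed under conjugation. For $H \le \sym_{n}$, let $N(H)$ be the subgroup generated by the members of $\mathcal{X}$ contained in $H$. Let $G$ be $p$-CM, and suppose that for every parabolic subgroup $H \le G$, the group $N(H)$ is $p$-CM and contains all the $p$-cycles and double $p$-cycles of $H$. Then $[G : N(G)]$ is prime to $p$.
\end{prop}
\begin{proof}
The hypotheses pass to parabolic subgroups. By induction on $\md{G}$, the index $[H : N(H)]$ is prime to $p$ for each proper parabolic subgroup $H$. Since $N(H) \le N \coloneqq N(G)$, the order of $HN/N$ is prime to $p$ as well.

Suppose that $p$ divides $[G : N]$, and choose a $p$-element $g \in G \setminus N$. By Proposition~\ref{prop:key},
\[
\ell(\langle g \rangle) = \ell(G) \le 2d(G/N) \le 2(p - 1).
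\]
A cycle of length $p^{e}$ contributes $p^{e} - 1$ to the left side, and $p^{2} - 1 > 2(p-1)$. So $g$ is a $p$-cycle or a double $p$-cycle. But then $g \in N$, a contradiction.
\end{proof}

\begin{thm} \label{thm:CM-small}
Let $\chr(k) = p \in \{2, 3\}$, and let $B$ be the subgroup generated by the bireflections in $G \le \sym_{n}$. Then $S^{G}$ is Cohen--Macaulay if and only if $p$ does not divide $[G : B]$.
\end{thm}
\begin{proof}
The ``if'' direction, which is in \cite{BSM}, follows from Lemma~\ref{lem:basic}. For the converse, we apply Proposition~\ref{prop:generation} to the family of subgroups generated by a bireflection. The groups $N(H)$ are $p$-CM by Lemma~\ref{lem:basic}. Transpositions, double transpositions, and $3$-cycles are bireflections, so it only remains to consider a double $3$-cycle that does not split in a parabolic subgroup $H$, with $p = 3$. By Corollary~\ref{cor:local}, it lies in a copy of $\Aff^{(2)} = \sym_{3}^{(2)}$ in $H$, and this group is generated by double transpositions.
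\end{proof}

For $p \ge 5$, this criterion fails: the group $\Aff^{(2)}$ is $p$-CM and contains no nontrivial bireflection.

\begin{thm} \label{thm:CM-large}
Let $\chr(k) = p \ge 5$ and $G \le \sym_{n}$. The following are equivalent:
\begin{enumerate}[label=(\arabic*), nosep]
\item The ring $S^{G}$ is Cohen--Macaulay.
\item Every $p$-cycle in $G$ lies in a copy of $\Aff^{+}$ in $G$, and the copies of $\Aff^{+}$ and $\Aff^{(2)}$ in $G$ generate a subgroup of index prime to $p$.
\item The group $G$ has a standard subgroup of index prime to $p$.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition~\ref{prop:standard} gives (2) $\Rightarrow$ (3), while Corollary~\ref{cor:standard-CM} and Lemma~\ref{lem:basic} give (3) $\Rightarrow$ (1).

Assume (1), and let $\mathcal{X}$ consist of the copies of $\Aff^{+}$ and $\Aff^{(2)}$. Each parabolic subgroup $H \le G$, including $G$ itself, is $p$-CM. By Corollary~\ref{cor:local}, every $p$-cycle in $H$ lies in a copy of $\Aff^{+}$ in $H$, and $N(H)$ contains all the $p$-cycles and double $p$-cycles of $H$. By Proposition~\ref{prop:standard}, the group $N(H)$ has a standard subgroup of index prime to $p$, and so is $p$-CM. Proposition~\ref{prop:generation} now gives (2).
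\end{proof}

\section{\texorpdfstring{$F$}{F}-rationality} \label{sec:F-rational}

Let $\chr(k) = p > 0$. We use the following standard facts about tight closure \cite{HH1, HH2}. A positively graded domain $R$ of finite type over $k$ is $F$-rational if and only if it is Cohen--Macaulay and one, equivalently every, ideal generated by a homogeneous system of parameters is tightly closed. If $R \subset S$ is a finite extension of domains with $S$ regular, then the tight closure of an ideal $I \subset R$ is $IS \cap R$.

\begin{lem} \label{lem:F-rational}
The ring $S^{G}$ is $F$-rational if and only if $G$ is $p$-CM and satisfies the following condition:
\begin{itemize}
\item[$(\dagger)$] every parabolic subgroup of order divisible by $p$ contains an odd permutation if $p$ is odd, and a transposition if $p = 2$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that $R \coloneqq S^{G}$ is Cohen--Macaulay. Let $I_{t} \subset R$ be generated by the $t$-th powers of the elementary symmetric polynomials. The natural map $H^{n}_{\fn}(R) \to H^{n}_{\fm}(S)$ is the direct limit of the maps $R/I_{t} \to S/I_{t}S$, and the transition maps of both systems are injective. So $R$ is $F$-rational if and only if the natural map is injective. By Theorem~\ref{thm:formula}, this means that $H^{n}_{c}(\RR^{n}/H; k) \to H^{n}_{c}(\RR^{n}; k)$ is injective for every parabolic subgroup $H$. By Proposition~\ref{prop:top}, the source is zero exactly when $H$ contains an element as in $(\dagger)$. Otherwise, the map is multiplication by $\md{H}$ on $k$.
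\end{proof}

\begin{thm} \label{thm:F-rational}
Let $\chr(k) = p > 0$ and $G \le \sym_{n}$. The following are equivalent:
\begin{enumerate}[label=(\arabic*), nosep]
\item The ring $S^{G}$ is $F$-rational.
\item The copies of $\Aff$ in $G$ generate a subgroup of index prime to $p$.
\item The group $G$ has a subgroup of index prime to $p$ that is a direct product, with disjoint supports, of copies of $\Aff$ and of symmetric groups $\sym_{m}$.
\end{enumerate}
\end{thm}
\begin{proof}
(2) $\Rightarrow$ (3). A group generated by copies of $\Aff$ is the direct product of its restrictions to its orbits. If $p \le 3$, then $\Aff = \sym_{p}$ is generated by transpositions, so each factor is a symmetric group. If $p \ge 5$, then by Lemma~\ref{lem:transitive}, each nontrivial factor is a symmetric group or has degree at most $p + 2$. In the latter case, it contains a copy of $\Aff$ with index prime to $p$.

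(3) $\Rightarrow$ (1). Let $E = \prod E_{i}$ be the given subgroup. By Lemma~\ref{lem:basic} and Corollary~\ref{cor:standard-CM}, each $E_{i}$ is $p$-CM, and hence so is $G$. Suppose that $G_{v}$ contains an element of order $p$. After conjugating, we may assume that this element lies in $E$. Since $E_{v} = \prod (E_{i})_{v}$, some $(E_{i})_{v}$ has order divisible by $p$. It is then a nontrivial Young subgroup or a whole copy of $\Aff$. Thus $(\dagger)$ holds.

(1) $\Rightarrow$ (2). We apply Proposition~\ref{prop:generation} to the family of copies of $\Aff$. By the implications already proved, the groups $N(H)$ are $p$-CM. The conditions of Lemma~\ref{lem:F-rational} pass to parabolic subgroups. So it suffices to show that they force every $p$-cycle in $G$ to lie in a copy of $\Aff$ in $G$, and every double $p$-cycle to split.

If $p = 2$, the first assertion is trivial. For a double transposition $g$, the group $G(g) \le \sym_{2} \times \sym_{2}$ contains a transposition by $(\dagger)$, so $g$ splits.

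Let $p$ be odd, and let $g$ be a $p$-cycle or a double $p$-cycle that does not split. Put $H \coloneqq G(g)$. The Frattini argument gives $H = (H \cap \alt_{n}) \, N_{H}(\langle g \rangle)$, so the normaliser contains an odd permutation by $(\dagger)$. The groups $\Aff^{+}$ and $\Aff^{(2)}$ consist of even permutations. By Corollary~\ref{cor:local}, the element $g$ is therefore a $p$-cycle, and the normaliser is a copy of $\Aff$.
\end{proof}

For $p \le 3$, condition (3) says that the transpositions generate a subgroup of index prime to $p$. Comparing with the criterion for $F$-regularity in \cite{Maithani}, we obtain:

\begin{cor}
In characteristics two and three, the invariant ring of a permutation group is $F$-rational if and only if it is $F$-regular. \qed
\end{cor}

\section{Multiplicative invariants}

Finally, let $L$ be a lattice of rank $n$, put $V \coloneqq L \otimes \RR$, and let $G \le \GL(L)$ be a finite group. The group algebra $k[L]$ is not positively graded, but it is closely related to a localisation of one of the rings in Section~\ref{sec:formula}.

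\begin{prop} \label{prop:multiplicative}
If $\chr(k) = p$, then $k[L]^{G}$ is Cohen--Macaulay if and only if $G$ is $p$-CM.
\end{prop}
\begin{proof}
Choose a $G$-stable rational polytope $\Pi_{0} \subset V$ with $0$ in its interior. Let $C \subset V \oplus \RR$ be the cone over $\Pi_{0} \times \{1\}$, and put
\[
R \coloneqq k[C \cap (L \oplus \ZZ)]^{G}, \qquad u \coloneqq (0, 1), \qquad t \coloneqq x^{u} \in R.
\]
Adding a trivial summand to $V$ does not affect whether $G$ is $p$-CM. So $R$ is Cohen--Macaulay if and only if $G$ is $p$-CM. Since $u \in C^{\circ}$, we have $R_{t} = k[L]^{G}[t^{\pm 1}]$. It remains to show that $R$ is Cohen--Macaulay whenever $R_{t}$ is.

For each lattice point $a \in C^{\circ}$, we have $a + u \in C^{\circ}$ and $G_{a+u} = G_{a}$, and multiplication by $t$ is an equivariant isomorphism of complexes $D_{-a-u} \to D_{-a}$. By Theorem~\ref{thm:formula}, the element $t$ acts surjectively on every $H^{i}_{\fn}(R)$. Write $R$ as a graded quotient of a polynomial ring $T$ of dimension $s$. By graded duality, $t$ acts injectively on $\Ext_{T}^{s-i}(R, T)$. If $R_{t}$ is Cohen--Macaulay, then for $i < \dim R$, these modules vanish after inverting $t$. Hence they vanish, and $R$ is Cohen--Macaulay.
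\end{proof}

\begin{thm} \label{thm:multiplicative}
For a finite group $G \le \GL(L)$, the following are equivalent:
\begin{enumerate}[label=(\arabic*), nosep]
\item The ring $\ZZ[L]^{G}$ is Cohen--Macaulay.
\item The group $G$ is generated by bireflections.
\item For every $a \in L$, the stabiliser $G_{a}$ is generated by bireflections.
\end{enumerate}
\end{thm}
\begin{proof}
By \cite[Lemma 3.2]{Lorenz}, the ring $\ZZ[L]^{G}$ is Cohen--Macaulay if and only if $\FF_{p}[L]^{G}$ is so for every $p$. By Proposition~\ref{prop:multiplicative}, condition (1) thus says that $G$ is $p$-CM for every $p$. Lemma~\ref{lem:basic} shows that this follows from (2) and passes to stabilisers. Since (3) trivially implies (2), it suffices to prove (1) $\Rightarrow$ (2). For this we adapt the argument of \cite[\S3]{Lange2}.

Let $B$ be the subgroup generated by the bireflections in $G$, and suppose that $Q \coloneqq G/B$ is nontrivial. Then $\ell \coloneqq \ell(G) \ge 3$. By induction on $\md{G}$, all proper parabolic subgroups lie in $B$. Lemma~\ref{lem:sphere} gives
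\begin{equation} \label{eq:vanishing}
H^{j}(Q, \FF_{p}) = 0 \quad \text{for all $p$ and all $0 < j < \ell - 1$}.
\end{equation}
Taking $j = 1$, we see that $Q$ is perfect.

Moreover, $Q$ acts freely on $\Sigma/B$, where $\Sigma$ is the unit sphere in $(V^{G})^{\perp}$. By Theorem~\ref{thm:Lange} and Brouwer's fixed point theorem, $\Sigma/B$ is a sphere. So the Sylow subgroups of $Q$ are cyclic or generalised quaternion \cite[\S VI.9]{Brown}. A group whose Sylow subgroups are all cyclic is solvable, so the Sylow $2$-subgroups of $Q$ are generalised quaternion. By \cite{Swan}, the $2$-period of $Q$ is then four. Thus $H^{4}(Q, \ZZ)$ has even order, and $H^{3}(Q, \FF_{2}) \neq 0$. Now \eqref{eq:vanishing} forces $\ell \le 4$.

The group $G$ acts faithfully on the lattice $L/L^{G}$ of rank $\ell$, so it embeds in $\GL_{4}(\ZZ)$. By Dade's classification \cite{Dade}, a finite nonsolvable subgroup of $\GL_{4}(\ZZ)$ embeds in $\sym_{5} \times \{\pm 1\}$. Therefore $Q \cong \alt_{5}$. But the Sylow $2$-subgroups of $\alt_{5}$ are Klein four-groups, a contradiction.
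\end{proof}

\end{document}
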